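\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\II}{\mathrm{II}}
\newcommand{\lf}{\mathit{lf}}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\fillrad}{FillRad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dimension-free bounds and positive scalar curvature]{Dimension-free Bounds for Filling Radius and Uryson Width under Positive Scalar Curvature}
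\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the filling radius and the codimension-two Uryson width of a complete $n$-manifold with scalar curvature at least $n(n-1)$ are bounded independently of $n$. We also find all $\gamma>0$ for which a positive lower bound on $-\gamma\Delta+\Sc$ controls these invariants.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the constant in the following conjecture of Gromov. Throughout, manifolds are smooth, connected and without boundary, and have dimension $n\geq3$.

\begin{conjecture}[\cite{GromovLarge,GromovDozen}]\label{conj:gromov}
A complete Riemannian manifold $(M^n,g)$ with $\Sc_g\geq\sigma^2>0$ satisfies $\fillrad(M)\leq c_n/\sigma$, and more strongly $\width_{n-2}(M)\leq c_n/\sigma$, with $c_n$ depending only on $n$.
\end{conjecture}

The two invariants are defined in Section \ref{sec:prelim}. For $n=3$ see \cite{GL,GromovFour}. Wang, Xie, Yu and Zhu \cite{WXYZ} treated spin manifolds of bounded geometry whose asymptotic dimension $d$ is finite with control function $\mathcal D$, and obtained $\fillrad_\Q(M)\leq\mathcal D(Ae^{Bd}/\sigma)$. Recent preprints of OpenAI prove Conjecture \ref{conj:gromov} in all dimensions \cite{OAwidth}, even under the weaker hypothesis $-4\Delta+\Sc_g\geq\sigma^2$ \cite{OAspectral,OAthree}. They make no attempt to optimize $c_n$. Round spheres show that $c_n$ grows at least linearly (Example \ref{ex:sphere}). We prove that linear growth is the correct order.

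\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that every complete Riemannian manifold $(M^n,g)$ with $\Sc_g\geq\sigma^2>0$ satisfies
\[
\fillrad(M)\leq\width_{n-2}(M)\leq \frac{Cn}{\sigma}.
\]
\end{theorem}

Thus, under the normalization $\Sc_g\geq n(n-1)$, a single constant works in all dimensions. By Gromov's inequality $\mathrm{sys}\leq6\fillrad$ \cite{GromovFilling}, the same is then true for the systole of closed essential manifolds.

Theorem \ref{thm:main} is a special case of our second result. For $\gamma,\sigma>0$, consider the spectral condition
\begin{equation}\label{eq:spectral}
\int_M\big(\gamma|\nabla\psi|^2+\Sc_g\,\psi^2\big)\geq\sigma^2\int_M\psi^2\quad\text{for all }\psi\in C_c^\infty(M).
\end{equation}
It becomes weaker as $\gamma$ grows. We put
\[
\mu=\min\Big\{1,\ (n-1)\Big(\frac{4n}{\gamma}-n+1\Big)\Big\}.
\]
Then $\mu=1$ for $\gamma\leq4$, and $\mu>0$ exactly when $\gamma<4n/(n-1)$.

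\begin{theorem}\label{thm:spectral}
\begin{enumerate}
\item If $\gamma<4n/(n-1)$, then every complete $(M^n,g)$ satisfying \eqref{eq:spectral} has
\[
\fillrad(M)\leq\width_{n-2}(M)\leq C(\mu)\,n/\sigma,
\]
where $C(\mu)$ depends only on $\mu$.
\item If $\gamma\geq4n/(n-1)$, then $\R^n$ has a complete metric that satisfies \eqref{eq:spectral} and has infinite filling radius.
\end{enumerate}
\end{theorem}

The same threshold occurs in the spectral band inequalities of \cite{HKKZ}. The core of the paper is a deformation theorem for the weighted scalar curvature \cite{Perelman}
\[
S(g,f)=\Sc_g+2\Delta_gf-|df|_g^2 .
\]

\begin{theorem}\label{thm:deform}
Let $(M^n,g)$ be complete and satisfy \eqref{eq:spectral} with $\gamma<4n/(n-1)$. Let $\{\varphi_i\}$ be a countable family of smooth functions with $|d\varphi_i|_g\leq1$, whose supports are compact and locally finite. Then for every $\varepsilon>0$ there are a complete metric $\hat g$ and smooth functions $\hat f$, $u_i$ on $M$ such that
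\[
S(\hat g,\hat f)\geq1,\qquad |du_i|_{\hat g}\leq\varepsilon,\qquad |u_i-\varphi_i|\leq C_0(\mu)\,n/\sigma .
\]
The constant $C_0(\mu)$ depends only on $\mu$.
\end{theorem}

The width bounds follow by applying the theorem of \cite{OAspectral,OAthree} to $\hat g$. Its constant disappears because $\varepsilon$ is arbitrary. This is the only place where we use a result of those preprints without proof. For spin manifolds we give a separate index-theoretic proof that $\fillrad_\Q(M)\leq Cn/\sigma$, which does not depend on them. It removes both the bounded geometry and the asymptotic dimension from \cite{WXYZ}. We do not find the best value of $C$, and ours is far from it; see the appendix.

Our method builds on the stretching construction of \cite{OAwidth,OAspectral}, which descends from the use of Jang's equation by Schoen and Yau \cite{SY} and from Gromov's $\mu$-bubbles \cite{GromovFour}. From these two preprints we take the following ideas: stretching only where the slope exceeds a threshold; letting the prescribed mean curvature, or \emph{pressure}, depend on the weight $f$; keeping a reserve of curvature that grows with $f$; charging the losses to a telescoping trace; and the cutoff that localizes the deformation. Slowing down coordinate functions with bounded displacement also appears in \cite{MWXYZ}.

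Here is an outline of what is added. First, we use an explicit two-term pressure \eqref{eq:pressure} that depends on the weight only through $f/n$. All estimates then have the same homogeneity in $n$, which gives the linear bound. The scale $f/n$ is familiar from weighted comparison geometry \cite{WY}. Second, for $\gamma>4$ the condition \eqref{eq:spectral} no longer gives a lower bound on $S$. We reduce it to $\Sc\geq cL^A$ with $A>2$, for a metric in which the $\varphi_i$ have an unbounded local Lipschitz constant $L$. Third, we remove $L$ by letting the slope threshold grow like a power of the weight and lowering the power in finitely many rounds.

Section \ref{sec:prelim} contains definitions and basic computations. Section \ref{sec:stretch} constructs the deformation, and Section \ref{sec:proof} proves the theorems. The appendix discusses sharpness and proves Theorem \ref{thm:spectral}(2).

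\section{Filling radius and weighted scalar curvature}\label{sec:prelim}

We write $k=n-1$.

\subsection{Filling radius and width}
Let $M$ be complete, and embed it isometrically in $L^\infty(M)$ by $x\mapsto\dist(x,\cdot)-\dist(x_0,\cdot)$. The filling radius $\fillrad(M)$ is the infimum of all $R$ such that $[M]$ vanishes in the locally finite homology of the $R$-neighborhood of $M$ \cite{GromovFilling}. The coefficients are $\mathbb Z$ if $M$ is orientable and $\mathbb Z_2$ otherwise, and $\fillrad_\Q$ refers to rational coefficients. The Uryson width $\width_d(M)$ is the infimum of all $D$ such that some continuous map from $M$ to a simplicial complex of dimension at most $d$ has all fibers of diameter at most $D$.

The next lemma is standard; compare \cite[Appendix 1]{GromovFilling} and \cite[Section 3]{WXYZ}.

\begin{lemma}\label{lem:nerve}
Let $\mathcal N$ be the nerve of a locally finite open cover of $M$ by sets of diameter at most $D$, and let $\Phi\colon M\to\mathcal N$ be given by a subordinate partition of unity. If $\Phi_*[M]=0$ in $H_n^{\lf}(\mathcal N)$, then the filling radius with the same coefficients is at most $D$. Consequently $\fillrad(M)\leq\width_{n-2}(M)$.
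\end{lemma}

\begin{proof}
Send each vertex of $\mathcal N$ to a point of the corresponding set, and extend linearly to a map $\mathcal N\to L^\infty(M)$. Its image lies in the $D$-neighborhood of $M$, and there its composition with $\Phi$ is linearly homotopic to the embedding. This proves the first claim.

Suppose that $F\colon M\to K^{n-2}$ has fibers of diameter less than $D$. Then $(F,\dist(x_0,\cdot))$ is a proper map into a locally finite subcomplex of $K\times[0,\infty)$, of dimension at most $n-1$. Pulling back a sufficiently fine cover gives a cover of $M$ as in the lemma with $\dim\mathcal N\leq n-1$.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.1]{OAspectral} for $n\geq4$, \cite{OAthree} for $n=3$}]\label{thm:OA}
For each $n\geq3$ there is $c_n<\infty$ with the following property. Every complete $n$-manifold satisfying \eqref{eq:spectral} with $\gamma=4$ and $\sigma=1$ admits a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most $c_n$.
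\end{theorem}

The hypothesis holds if $S(g,f)\geq1$, since $(-4\Delta+\Sc_g)e^{-f/2}=S(g,f)e^{-f/2}$.

\subsection{Stretching across level sets}
Let $f$ and $u$ be smooth functions on $(M,g)$, and put $\dv_fY=\dv Y-Y(f)$. On the set where $p=|\nabla u|$ is positive, let $\nu=\nabla u/p$. For a function $v$ on $M$ we write $v'=\nu(v)$. We denote by $\nabla^T$, $\Delta_\Sigma$, $\II$ and $H=\dv\nu$ the gradient, Laplacian, second fundamental form and mean curvature of the level sets $\Sigma$ of $u$. Recall that
\begin{equation}\label{eq:riccati}
\nabla_\nu\nu=\nabla^T\log p,\qquad H'=-|\II|^2-\Ric(\nu,\nu)+\Delta_\Sigma\log p-|\nabla^T\log p|^2 .
\end{equation}
Given a smooth function $0<\theta<1$, put $s=\sqrt{1-\theta^2}$, $a=-\log\theta$, and
\begin{equation}\label{eq:stretch}
\tilde g=g+(\theta^{-2}-1)\,\nu^\flat\otimes\nu^\flat,\qquad \tilde f=f+a,\qquad X=s\nu,\qquad h=\dv_fX .
\end{equation}
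This deformation preserves the measure $e^{-f}d\mathrm{vol}_g$, and $\tilde g^{-1}=g^{-1}-X\otimes X$. The following computation is also found in \cite[Section 3]{OAspectral}.

\begin{lemma}\label{lem:identity}
We have
\[
S(\tilde g,\tilde f)-S(g,f)=s^2|\II|^2+\frac{s'^2}{\theta^2}+h^2+2X(h)+|\nabla^T\log p|^2-|\nabla^T\log(\theta p)|^2 .
\]
\end{lemma}

\begin{proof}
Put $Q(Y)=(\dv_fY)^2+2Y(\dv_fY)$. The Gauss equation, \eqref{eq:riccati}, and the formula $\Delta f=f''+Hf'+\Delta_\Sigma f-\langle\nabla^T\log p,\nabla f\rangle$ give
\[
S(g,f)=S(g|_\Sigma,f+\log p)-|\nabla^T\log p|^2-|\II|^2-Q(\nu).
\]
The deformation multiplies $p$, $\nu$ and $\II$ by $\theta$. It leaves $g|_\Sigma$, $f+\log p$ and the weighted divergence unchanged. Now
\[
Q(\theta\nu)=\theta^2Q(\nu)+4\theta\theta'\dv_f\nu+\theta'^2+2\theta\theta'' .
\]
Adding the same formula for $s$ and using $\theta^2+s^2=1$, we get $Q(\nu)-Q(\theta\nu)=Q(s\nu)+\theta'^2+s'^2$. Finally, $\theta'^2+s'^2=s'^2/\theta^2$.
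\end{proof}

The choice $\theta=(1+p^2)^{-1/2}$ gives the graph metric $\tilde g=g+du^2$, with $s=\theta p$. In this case, for $f=0$ and $0\leq\vartheta\leq1$, we claim that on all of $M$
\begin{equation}\label{eq:graph}
S(\tilde g,a)\geq\Sc_g+h^2+2X(h)+\vartheta|da|_{\tilde g}^2+(1-\vartheta)\frac{s^2h^2}{k},\qquad sp\geq e^a-1 .
\end{equation}
Indeed, the last two terms in Lemma \ref{lem:identity} add up to $(1-\theta^4)|\nabla^T\log p|^2\geq|\nabla^Ta|^2$, and $\theta^2a'^2\leq s'^2/\theta^2$. This gives the case $\vartheta=1$. Since $h=sH+s'$, we also have
\[
s^2|\II|^2+s'^2/\theta^2\geq h^2/(k+\theta^2)\geq s^2h^2/k,
\]
which gives the case $\vartheta=0$. Moreover $sp=\theta^{-1}-\theta\geq e^a-1$. The inequalities are trivial in the interior of $\{p=0\}$, so they hold everywhere by continuity.

\subsection{Graphs of prescribed mean curvature}
We use two standard facts about the quasilinear divergence form equations below. First, once $(u,du)$ is confined to a compact subset of the domain of the equation, the equation is uniformly elliptic. There is then a local H\"older bound on $du$ that depends on the right side only through its supremum \cite[Theorem 13.1]{GT}, and Schauder theory bounds all higher derivatives. Second, on a closed manifold the linearization is invertible if the right side is strictly increasing in $u$. So height and gradient bounds suffice for the continuity method.

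We also use that a compact subset of $M$ has a neighborhood that embeds in a closed manifold $N$, namely the double of a compact domain. The metric extends to $N$. Functions extend by composition with a smooth map $N\to M$ that is the identity on this neighborhood.

\begin{lemma}\label{lem:global}
Let $(M,g)$ be any Riemannian manifold, $\varphi$ a smooth function, and $I$ an open interval. Let $B(x,t)$ be smooth on $M\times I$ with $B_t>0$. Assume that $B$ tends to $-\infty$ and $+\infty$ at the lower and upper ends of $I$, locally uniformly in $x$. Then there is a smooth $u$ with $u-\varphi\in I$ and
\[
\dv\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)=B(x,u-\varphi).
\]
\end{lemma}

\begin{proof}
We derive local estimates, following \cite{Korevaar} and \cite[Section 3]{OAspectral}. On a small ball $B(x_0,R)$ choose a smooth radial function $v\geq0$ that vanishes on $B(x_0,R/2)$ and equals $(R-\dist(x_0,\cdot))^{-1}$ near the boundary. The graphs of $\varphi\pm v$ have bounded mean curvature. Hence $B(x,u-\varphi)\leq C$ at a maximum of $u-\varphi-v$, and $B(x,u-\varphi)\geq-C$ at a minimum of $u-\varphi+v$. This confines $u-\varphi$ on $B(x_0,R/2)$ to a compact subset of $I$.

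On the graph $\Gamma$ of $u$, with unit normal $\mathbf n$ and mean curvature $h$, the function $\theta=(1+p^2)^{-1/2}$ satisfies
\[
\Delta_\Gamma\theta+\big(|\II_\Gamma|^2+\Ric(\mathbf n,\mathbf n)\big)\theta=-\theta^2\langle\nabla u,\nabla h\rangle .
\]
As $B_t>0$, this gives $\Delta_\Gamma\theta\leq C\theta-c$ over $B(x_0,R/2)$, with $c>0$. Let $0\leq\zeta\leq1$ be a cutoff supported in this ball, and let $\Lambda=\max\zeta/\theta$. Since $h$ is bounded, so is $\Delta_\Gamma\zeta$. At the maximum point $\theta\leq1/\Lambda$ and $\Delta_\Gamma\theta\geq\Delta_\Gamma\zeta/\Lambda$. Thus $c\leq C/\Lambda$, which is a local gradient bound.

If $M$ is closed, apply the continuity method to the data $\tau\varphi$ and $\tau B+(1-\tau)B(x_0,\cdot)$. At $\tau=0$ there is a constant solution. In general, solve on closed manifolds containing larger and larger compact subsets of $M$, and pass to a limit using the local estimates.
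\end{proof}

\section{Reducing Lipschitz constants}\label{sec:stretch}

Fix $j\geq0$ and $\lambda>0$ with $(j+1)\lambda\leq1/8$. For a weight $f\geq0$ we put
\[
y=1+\frac{\lambda f}{n},\qquad w=y^j,\qquad z=y^{j+1},\qquad m=\frac{(j+1)\lambda}{n}.
\]
The logarithmic derivatives of $w$ and $z$ with respect to $f$ are $\omega_0=j\lambda/(ny)$ and $\omega=m/y$. They satisfy $\omega_0\leq\omega\leq1/(8n)$. We define
\[
S_j(g,f)=S(g,f)-\omega_0|df|_g^2 .
\]
A tilde on these quantities means that they are evaluated at $\tilde f$. For Theorem \ref{thm:main}, only the case $j=0$, $L=1$ of this section is needed.

\subsection{One function}

\begin{proposition}\label{prop:step}
For $j\geq0$ and $0<\iota\leq1$ there is a constant $C_1=C_1(j,\iota)$ with the following property. Let $g\geq g_0$ be complete metrics on $M^n$, let $f\geq0$ be smooth, and let $L\geq1$ be continuous. Let $\varphi\in C_c^\infty(M)$ satisfy $|d\varphi|_{g_0}\leq16L$. Let $\sigma,\varepsilon>0$, and put $\delta=1/(14m\sigma)$. Then there are a metric $\tilde g\geq g$ and smooth functions $\tilde f\geq f$ and $u$ such that:
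\begin{enumerate}
\item $\tilde g=g$, $\tilde f=f$ and $u=0$ outside the $6\delta$-neighborhood of $\supp\varphi$ in $g_0$;
\item $|u-\varphi|\leq\delta$ and $|du|_{\tilde g}\leq2w$;
\item the quantity $E=\big(S_j(\tilde g,\tilde f)-\sigma^2\tilde z^2\big)-\big(S_j(g,f)-\sigma^2z^2\big)$ satisfies
\[
E\geq-C_1m\sigma^2L^{2+\iota}y^{1+\iota}\,(\tr_gg_0-\tr_{\tilde g}g_0)-\varepsilon .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the equation.}
Fix a smooth nondecreasing function $\chi$ on $[0,\infty)$ such that $\chi=1$ on $[0,1]$, and $\chi(\tau)/\tau$ is nonincreasing and at least $1/2$. For instance, let $\log\chi(e^q)$ be a mollification of $\max\{0,q-\log2\}$. Let $0<\eta\leq1$. For any function $u$ put
\[
P=p/w,\qquad \theta^{-2}=\chi(P^2)+\eta^2P^2,\qquad \rho=\sqrt{s^2+\eta^2},
\]
and define $\tilde g$, $\tilde f$, $X$ by \eqref{eq:stretch}. These are smooth functions of $x$ and $du$, also at $du=0$, where $\tilde g=g$ and $\tilde f=f$. The operator $u\mapsto\dv_fX$ is elliptic, because $s/P$ and $ds/dP$ are positive. We have $0\leq da/d\log P\leq1$ and $|du|_{\tilde g}=\theta p\leq2w$, and
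\begin{equation}\label{eq:profile}
\begin{cases}
s\leq\eta P,\quad \rho^2\leq2\eta^2,\quad\theta^{-1}\leq\sqrt2&\text{if }P\leq1,\\
s^2\leq\rho^2\leq3s^2,\quad \theta^{-1}\leq\sqrt2\,P&\text{if }P\geq1 .
\end{cases}
\end{equation}

Define $\alpha\in(0,1)$ by $2\alpha(j+2)=\iota(1-\alpha)$. Let $\beta$ be the odd solution of
\[
\dot\beta=c_\alpha(1+\beta^2)^{(1+\alpha)/2},
\]
with $c_\alpha$ chosen so that $\beta$ blows up at $\pm1$. For $|t|<\delta$ the pressure is
\begin{equation}\label{eq:pressure}
b(t,f)=b_1+b_2,\qquad b_1=6m\sigma^2zt,\qquad b_2=\frac{\sigma\beta(t/\delta)}{z}.
\end{equation}
Its partial derivatives are
\begin{equation}\label{eq:bder}
b_t=m\sigma^2(6z+14\dot\beta/z),\qquad b_f=\omega(b_1-b_2).
\end{equation}

Choose a smooth function $0\leq\xi_0\leq1$ with $|d\xi_0|_{g_0}\leq1/(4\delta)$ that equals $1$ near $\supp\varphi$ and is supported in the $5\delta$-neighborhood of $\supp\varphi$. For $0<r<1$ put $\xi=r+(1-r)\xi_0^2$. Then
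\begin{equation}\label{eq:xi}
\delta|\nabla\xi|\leq1/2,\qquad \delta^2|\nabla\xi|^2\leq\xi .
\end{equation}
Embed the closed $6\delta$-neighborhood of $\supp\varphi$ in a closed manifold $N$. Extend $g$ and $f\geq0$ to $N$, and extend $\varphi$ and $\xi_0$ by zero. On $N$ we solve
\begin{equation}\label{eq:pde}
h=\dv_fX=\rho\,b(t,f),\qquad t=\frac{u-\varphi}{\xi}\in(-\delta,\delta).
\end{equation}

\emph{Step 2: existence.}
Replace $\varphi$ by $\tau\varphi$ with $0\leq\tau\leq1$. For $\tau=0$ the function $u=0$ is a solution. In this step the constants may depend on all the data and on $\eta$, but not on $r$ or $\tau$.

At a point where $t$ attains its maximum $t_0$, the function $\tau\varphi+t_0\xi$ touches $u$ from above. This function is bounded in $C^2$, so $\eta\,b(t_0,f)\leq C$ there. The minimum is treated in the same way. Hence $|t|\leq\delta_1<\delta$, and $h$ is bounded.

Consider a maximum point of $P$, and assume $P\geq1$ there. At this point
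\[
s'=\rho'=0,\qquad s''\leq0,\qquad \Delta_\Sigma\log P\leq0,\qquad\nabla\log p=\nabla\log w .
\]
Since $h=s'+s(H-f')$ and $s\geq\eta/\sqrt2$, the mean curvature $H$ is bounded. Thus $\Delta_\Sigma\log w$ and $f''$ are bounded, and \eqref{eq:riccati} gives $H'\leq C$. Therefore
\[
\rho(b_tt'+b_ff')=h'=s''+s(H'-f'')\leq C .
\]
It follows that $t'\leq C$. As $\xi t'=p-\tau\varphi'-t\xi'$ and $\xi\leq1$, we get $p\leq C$ at this point. So $P$ is bounded on $N$, and the continuity method solves \eqref{eq:pde}. The solution is bounded in a H\"older space $C^{1,\alpha'}$, uniformly in $r$.

\emph{Step 3: the change in $S_j$.}
We work at a point with $p>0$. Since $\tilde\omega_0\leq\omega_0$, the change in $S_j$ is at least the expression in Lemma \ref{lem:identity} minus $\omega_0(|d\tilde f|^2_{\tilde g}-|df|_g^2)$. We have $\nabla\log p=\nabla\log P+\omega_0\nabla f$. So the terms involving tangential gradients add up to
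\[
2\langle\nabla^Ta,\nabla^T\log P\rangle-(1+\omega_0)|\nabla^Ta|^2,
\]
which is nonnegative because $0\leq da/d\log P\leq1$. The cancellation of $\nabla^Tf$ here is the reason for the gradient term in $S_j$.

For the remaining terms put
\[
v_1=sH,\qquad v_2=h+s',\qquad v_3=sf'=v_1+v_2-2h,\qquad h_f=\rho b_f .
\]
From $\theta^2a'=ss'$ and $\rho\rho'=ss'$ we get
\begin{gather*}
\theta^2(f'+a')^2-f'^2=-v_3^2+2v_3s'+s^2s'^2/\theta^2,\\
X(h)=(s/\rho)^2hs'+h_fv_3+s\rho\,b_tt' .
\end{gather*}
Moreover $1-\omega_0s^2\geq\theta^2$, and $h^2+2(s/\rho)^2hs'+s'^2\geq v_2^2/2$ because $s\leq\rho$. Hence
\begin{align*}
S_j(\tilde g,\tilde f)&-S_j(g,f)-2s\rho\,b_tt'\\
&\geq\frac{v_1^2}{k}+\frac{v_2^2}{2}+\omega_0(v_3^2-2v_3s')+2h_fv_3\\
&=\Big(\frac1k+\omega_0\Big)v_1^2+2v_1(h_f-\omega_0h)+\Big(\frac12-\omega_0\Big)v_2^2+2v_2(h_f+\omega_0h)-4hh_f\\
&\geq-4hh_f-k(h_f-\omega_0h)^2-4(h_f+\omega_0h)^2\\
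&\geq-4hh_f-4n(h_f^2+\omega_0^2h^2).
\end{align*}
By \eqref{eq:bder}, $-bb_f=\omega(b_2^2-b_1^2)$ and $b_f^2+\omega_0^2b^2\leq2\omega^2(b_1^2+b_2^2)$. Recall that $8n\omega\leq1$. We also have
\[
\tilde z^2-z^2\leq z^2(e^{2\omega a}-1)\leq2\omega z^2(e^a-1)\leq2\omega z^2s^2/\theta .
\]
Altogether,
\begin{equation}\label{eq:E}
E\geq\rho^2\omega(3b_2^2-5b_1^2)+2s\rho\,b_tt'-2\sigma^2\omega z^2s^2/\theta .
\end{equation}

\emph{Step 4: small slope.}
Suppose $P\leq1$. In this step the constants may depend on the data, but not on $\eta$ or $r$. On $\supp\varphi$ we have $st'=s(p-\varphi')\geq-C\eta$. Elsewhere, \eqref{eq:profile} and \eqref{eq:xi} give
\[
st'\geq-\eta p\,(\delta|\nabla\xi|-p)_+/\xi\geq-\eta .
\]
Thus $E\geq\rho^2(3\omega b_2^2-Cb_t-C)$. Since $\dot\beta=o(\beta^2)$ at $\pm1$, the bracket is bounded below, and $E\geq-C\eta^2$. We now fix $\eta$ so that $C\eta^2\leq\varepsilon$.

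\emph{Step 5: large slope.}
Suppose $P\geq1$, so that $p\geq w\geq1$. Note that $\omega z^2=mzw$ and $(m\sigma\delta)^2=1/196$. By \eqref{eq:profile},
\[
5\rho^2\omega b_1^2+2\sigma^2\omega z^2s^2/\theta\leq\Big(\frac{540}{196}+2\sqrt2\Big)m\sigma^2zs^2p\leq s^2p\,b_t .
\]
So \eqref{eq:E} gives
\[
E\geq3\omega s^2b_2^2+b_t(2s\rho\,t'-s^2p).
\]
If $t'\geq p/2$, then $E\geq0$. By \eqref{eq:xi}, this covers all points outside $\supp\varphi$. At any other point $t'=p-\varphi'$ with $\varphi'>p/2\geq w/2$. As $s\leq\rho\leq2s$, we then obtain
\[
E\geq s^2(3\omega b_2^2-4b_t\varphi')=m\sigma^2s^2\big(3Y^2-24z\varphi'-56\varphi'\dot\beta/z\big),\qquad Y=\frac{|\beta|}{z\sqrt y}.
\]
From here on, $C$ depends only on $j$ and $\iota$. We have $\varphi'/z\leq z\varphi'\leq2y\varphi'^2$ and $\dot\beta\leq c_\alpha(1+|\beta|^{1+\alpha})$. By Young's inequality and the choice of $\alpha$,
\begin{align*}
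56c_\alpha\varphi'|\beta|^{1+\alpha}/z&=56c_\alpha Y^{1+\alpha}\cdot\varphi'z^\alpha y^{(1+\alpha)/2}\\
&\leq3Y^2+C\varphi'^{\,2/(1-\alpha)}y^{1+\iota}.
\end{align*}
Finally, $\varphi'\leq16L|\nu|_{g_0}$, $|\nu|_{g_0}\leq1$, and $2\leq2/(1-\alpha)\leq2+\iota$. Therefore
\[
E\geq-C_1m\sigma^2L^{2+\iota}y^{1+\iota}s^2|\nu|_{g_0}^2 .
\]
Since $s^2|\nu|_{g_0}^2=\tr_gg_0-\tr_{\tilde g}g_0$, we have proved (3) wherever $p>0$. In the interior of $\{p=0\}$ we have $E=0$. By continuity, (3) holds on the whole $6\delta$-neighborhood of $\supp\varphi$.

\emph{Step 6: cutting off.}
We claim that, as $r\to0$, $u$ tends to zero in $C^3$ on compact subsets of $N\setminus\supp\xi_0$. On this set $u=rt$. Since $X$ vanishes at $du=0$, equation \eqref{eq:pde} reads in local coordinates
\[
a^{il}\partial_i\partial_lu+c^i\partial_iu=qu/r,\qquad q\geq q_0>0 .
\]
By Step 2, the coefficients $a^{il}$ and $c^i$ are bounded, and the operator is elliptic, uniformly in $r$. On a coordinate cube $\{|x_i|\leq R\}$, compare $\pm u$ with $\delta\sum_i\cosh(\kappa x_i)/\cosh(\kappa R)$, where $\kappa$ is a small multiple of $r^{-1/2}$. This gives $|u|\leq Ce^{-c/\sqrt r}$ locally.

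Interpolation with the $C^{1,\alpha'}$ bound shows that $u/r\to0$ in $C^1$. Schauder estimates for \eqref{eq:pde} then bound $u$ in $C^{2,\alpha'}$. Repeating the argument, $u/r\to0$ in $C^2$, $u$ is bounded in $C^{3,\alpha'}$, and $u\to0$ in $C^3$.

Choose a cutoff $0\leq\zeta\leq1$ that equals $1$ near $\supp\xi_0$ and is supported in the open $6\delta$-neighborhood of $\supp\varphi$. Replace $u$ by $\zeta u$, regarded as a function on $M$, and define $\tilde g$ and $\tilde f$ from it as in Step 1. Then (1) and (2) hold. In the interior of $\{\zeta=1\}$, inequality (3) has been proved. On the rest of $\supp\zeta$, the pair $(\tilde g,\tilde f)$ tends to $(g,f)$ in $C^2$ as $r\to0$. So $E\geq-\varepsilon$ there for small $r$.
\end{proof}

\subsection{A family of functions}
We call a pair $(j,A)$ with $j\geq0$ and $A>0$ \emph{admissible} if
\[
\frac2A+\frac1{2j+2}<1 .
\]
In the rest of the paper, a \emph{family} is a countable family of smooth functions whose supports are compact and locally finite.

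\begin{proposition}\label{prop:round}
For each admissible pair there is $\lambda_0(j,A)>0$, independent of $n$, such that the following holds for $\lambda\leq\lambda_0$. Let $g_0$ be complete, $f_0\geq0$ smooth, $L\geq1$ continuous, and $\{\varphi_i\}$ a family. Assume that
\[
S_j(g_0,f_0)\geq\sigma^2\big(y_0^{2j+2}+L^A\big),\qquad |d\varphi_i|_{g_0}\leq16L,
\]
where $y_0=1+\lambda f_0/n$. Then there are a complete metric $g$, a smooth $f\geq0$ and a family $\{u_i\}$ with
\[
S_j(g,f)\geq\tfrac12\sigma^2y^{2j+2},\qquad |du_i|_g\leq2y^j,\qquad |u_i-\varphi_i|\leq\frac{n}{\lambda\sigma}.
\]
\end{proposition}

\begin{proof}
Choose $\iota\in(0,1]$ with $\frac{2+\iota}{A}+\frac{1+\iota}{2j+2}\leq1$. Then choose $\lambda_0$ with $(j+1)\lambda_0\leq1/8$ and $C_1(j+1)\lambda_0\leq1/2$. Apply Proposition \ref{prop:step} to $\varphi_1,\varphi_2,\dots$ in turn. Use the same $g_0$ each time, and errors $\varepsilon_i$ of sum at most $\sigma^2/2$.

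Since $g_0$ is complete, the $6\delta$-neighborhoods of the supports are relatively compact and locally finite. So the process stabilizes on compact sets and yields smooth $g\geq g_0$ and $f\geq f_0$. The metric and the weight only increase, so the bounds on $|du_i|$ persist.

At each point, the decrements of the trace of $g_0$ add up to at most $n$. By Young's inequality, the total loss from these terms is at most
\[
C_1mn\sigma^2L^{2+\iota}y^{1+\iota}\leq\tfrac12\sigma^2\big(L^A+y^{2j+2}\big).
\]
Summing (3) over $i$, we get
\[
S_j(g,f)-\sigma^2y^{2j+2}\geq\sigma^2L^A-\tfrac12\sigma^2\big(L^A+y^{2j+2}\big)-\tfrac12\sigma^2 .
\]
As $L\geq1$, this is the required bound.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{The initial metric}
If $\Sc_g\geq\sigma^2$, the next lemma is trivial: take $g_0=g$, $f_0=0$, $L=1$, $A=6$ and $\sigma_0=\sigma/2$. For $\gamma=4$, a related preparation without conformal change is made in \cite[Section 3]{OAspectral}.

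\begin{lemma}\label{lem:initial}
Let $(M^n,g)$ be complete and satisfy \eqref{eq:spectral} with $\mu>0$. Then there are a complete metric $g_0$, a smooth $f_0\geq0$ and a continuous $L\geq1$ such that
\[
g\leq L^2g_0,\qquad S(g_0,f_0)\geq\sigma_0^2\big(L^A+e^{f_0}\big)+|df_0|^2_{g_0}.
\]
Here $A>2$ and $\sigma_0/\sigma>0$ depend only on $\mu$.
\end{lemma}

\begin{proof}
\emph{Step 1: a conformal change.}
Rescale so that $\sigma=1$. There is a smooth $\psi>0$ with $-\gamma\Delta\psi+\Sc_g\psi\geq\psi$. It is a first eigenfunction if $M$ is closed, and is given by \cite{FCS} otherwise. Put $U=-\frac{\gamma}{2k}\log\psi$ and $\bar g=e^{-2U}g$. The conformal change formula gives
\[
\Sc_{\bar g}\geq e^{2U}+c\,|dU|^2_{\bar g},\qquad c=\frac{4k^2}{\gamma}-k(k-1)\geq(1+\mu)\frac kn .
\]
Choose $\ell>1$ and $0<\vartheta<1$ with $\ell^2=(1-\vartheta)(1+\mu)$, so that $\ell^2/c\leq(1-\vartheta)n/k$. These numbers, and the constants $\kappa_1,\kappa_2,c_1,c_2>0$ below, depend only on $\mu$.

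\emph{Step 2: a graph that follows $U$.}
For $u>0$ put $r=\kappa_2u/n$, $t=U+\log r$ and $Z=\cosh\ell t$. We prescribe the mean curvature of the graph of $u$ over $(M,\bar g)$ to be
\[
h=\kappa_1r^{-1}\sinh\ell t .
\]
Then $\partial h/\partial r\geq(\ell-1)\kappa_1r^{-2}Z>0$, and $h$ ranges over all of $\R$ because $\ell>1$. So Lemma \ref{lem:global} gives a solution. Let $\tilde g=\bar g+du^2$. We have
\[
X(h)\geq(\ell-1)\kappa_1\kappa_2\frac{Zsp}{nr^2}-\ell\kappa_1\frac{Zs}{r}|dU|_{\bar g},
\]
and
\[
2\ell\kappa_1\frac{Zs}{r}|dU|_{\bar g}\leq c|dU|_{\bar g}^2+(1-\vartheta)\frac nk\,s^2\Big(h^2+\frac{\kappa_1^2}{r^2}\Big).
\]
Also $h^2+(1-\vartheta)s^2h^2/k\geq\vartheta h^2+(1-\vartheta)(n/k)s^2h^2$. Hence \eqref{eq:graph} yields
\begin{align*}
r^2S(\tilde g,a)\geq{}&e^{2t}+\vartheta\kappa_1^2\sinh^2\ell t-2\kappa_1^2\\
&+2(\ell-1)\kappa_1\kappa_2Z\frac{e^a-1}{n}+\vartheta r^2|da|_{\tilde g}^2 .
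\end{align*}
Fix $\kappa_1$ so small that the first line on the right is at least $\vartheta\kappa_1^2Z^2/2$ for all $t\in\R$. This is possible because $t$ is bounded below on the set where $\vartheta\sinh^2\ell t\leq6$.

Let $\Delta_a$ be the Laplacian of $\tilde g$ with weight $a$. Then $|du|_{\tilde g}\leq1$ and
\[
\Delta_au=\dv(\theta X)=\theta h-\langle du,da\rangle_{\tilde g}.
\]
So the weight $F=a+k\log r$ satisfies
\begin{align*}
r^2\big(S(\tilde g,F)-S(\tilde g,a)\big)&=r^2\big(2k\Delta_a\log u-k^2|d\log u|_{\tilde g}^2\big)\\
&\geq-2\kappa_2\big(\kappa_1Z+r|da|_{\tilde g}\big)-\kappa_2^2\\
&\geq-\vartheta r^2|da|_{\tilde g}^2-\big(2\kappa_1\kappa_2+\kappa_2^2+\kappa_2^2/\vartheta\big)Z^2 .
\end{align*}
Fix $\kappa_2$ so that the last bracket is at most $\vartheta\kappa_1^2/4$.

The metric $g_*=e^{-2F/k}\tilde g$ has scalar curvature $e^{2F/k}\big(S(\tilde g,F)+|dF|_{\tilde g}^2/k\big)$. Using $Z/n\leq Z^2/2$, we conclude that
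\[
\Sc_{g_*}\geq c_1e^{2a/k}\big(Z^2+Ze^a/n\big).
\]
Put $A=4\ell/(\ell+1)\in(2,3)$, so that $\ell(4-A)=A$. The bracket is at least the geometric mean of its two terms with weights $1-(A-2)/k$ and $(A-2)/k$. Since $n^{1/k}\leq2$, it is therefore at least $\frac12Z^{4-A}e^{(A-2)a/k}$. Put $L=\exp(\max\{t,0\}+a/k)$. Then
\[
\Sc_{g_*}\geq c_2L^A,\qquad g\leq e^{2U}\tilde g=e^{2t+2a/k}g_*\leq L^2g_* .
\]

\emph{Step 3: restoring completeness.}
Multiply both $g$ and $g_*$ by $c_2$, so that $\Sc_{g_*}\geq L^A$. Choose a smooth proper function $\varphi$ with $|d\varphi|_g\leq1$. Then $|d\varphi|_{g_*}\leq L$. Let $\Theta$ be the odd solution of $\dot\Theta=\frac18(1+\Theta^2)^{1-1/A}$. It blows up at the ends of a bounded interval, since $A>2$.

By Lemma \ref{lem:global}, there is a function $v$ whose graph over $(M,g_*)$ has mean curvature $\Theta(v-\varphi)$. As $v-\varphi$ is bounded, $v$ is proper, and $g_0=g_*+dv^2$ is complete. Put $f_0=\frac12\log(1+|dv|_{g_*}^2)$. Young's inequality gives $2\dot\Theta L\leq\frac14(1+\Theta^2+L^A)$. By \eqref{eq:graph} with $\vartheta=1$,
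\begin{align*}
S(g_0,f_0)-|df_0|_{g_0}^2&\geq L^A+\Theta^2+2\dot\Theta\,(e^{f_0}-1-L)\\
&\geq\tfrac12L^A+\tfrac14(e^{f_0}-1)\geq\tfrac14\big(L^A+e^{f_0}\big).
\end{align*}
Undoing the rescalings proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deform}}
Take $g_0,f_0,L,A,\sigma_0$ from Lemma \ref{lem:initial}. Choose an integer $J\geq0$ such that $(J,A)$ is admissible. For $l=0,1,2,\dots$ put
\[
j_l=\max\{J-l/2,0\},\qquad\sigma_l=2^{-l}\sigma_0 .
\]
Let $A_0=A$. Let $A_{l+1}=2+2/j_l$ if $j_l>0$, and $A_{l+1}=6$ otherwise. All pairs $(j_l,A_l)$ are admissible, because $\frac{j}{j+1}+\frac1{2j+1}<1$ for $j>0$. Only finitely many different pairs occur, and they depend only on $\mu$. We can therefore fix $\lambda=\lambda(\mu)$ below all the numbers $\lambda_0(j_l,A_l)$.

We apply Proposition \ref{prop:round} in rounds $l=0,1,2,\dots$, with parameters $j_l,A_l,\sigma_l$. Round $0$ starts from $g_0$, $f_0$, $L$ and $\varphi_i^{(0)}=\varphi_i$. Its hypotheses hold because $y_0^{2J+2}\leq e^{f_0}$ and $\omega_0\leq1$.

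Let $g_{l+1}$, $f_{l+1}$ and $u_i^{(l)}$ be the output of round $l$. Put
\[
y_{l+1}=1+\lambda f_{l+1}/n,\qquad L_{l+1}=y_{l+1}^{j_l},\qquad\varphi_i^{(l+1)}=8u_i^{(l)} .
\]
Then $|d\varphi_i^{(l+1)}|_{g_{l+1}}\leq16L_{l+1}$. Since $S_{j_{l+1}}\geq S_{j_l}$, we also have
\[
S_{j_{l+1}}(g_{l+1},f_{l+1})\geq\tfrac12\sigma_l^2y_{l+1}^{2j_l+2}\geq\sigma_{l+1}^2\big(y_{l+1}^{2j_{l+1}+2}+L_{l+1}^{A_{l+1}}\big).
\]
So the next round can be carried out.

Stop after round $l$, where $l\geq2J$, and put $u_i=8^{-l}u_i^{(l)}$. Then
\[
|u_i-\varphi_i|\leq\sum_{q=0}^l\frac{8^{-q}\,n}{\lambda\sigma_q}\leq\frac{2n}{\lambda\sigma_0}=:C_0(\mu)\frac n\sigma .
\]
As $j_l=0$, the pair $\hat g=\frac12\sigma_l^2g_{l+1}$, $\hat f=f_{l+1}$ satisfies $S(\hat g,\hat f)\geq1$ and $|du_i|_{\hat g}\leq3\cdot4^{-l}/\sigma_0$. It remains to take $l$ large. \qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:spectral}(1)}\label{sec:width}
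A pointwise bound $\Sc_g\geq\sigma^2$ implies \eqref{eq:spectral} with $\gamma=4$, for which $\mu=1$. So it suffices to prove Theorem \ref{thm:spectral}(1).

Put $D=C_0(\mu)n/\sigma$, and let $\{x_i\}$ be a maximal $D$-separated subset of $(M,g)$. Choose smooth functions $\varphi_i$ with $|d\varphi_i|_g\leq1$ that are supported in $B(x_i,7D)$ and are at least $5D$ on $B(x_i,D)$. Theorem \ref{thm:deform} gives $\hat g$, $\hat f$ and functions $u_i$ with
\begin{equation}\label{eq:ui}
u_i\geq4D\ \text{ on }B(x_i,D),\qquad u_i\leq D\ \text{ outside }B(x_i,7D),\qquad|du_i|_{\hat g}\leq\varepsilon .
\end{equation}
Take $\varepsilon=D/c_n$, and apply Theorem \ref{thm:OA} to $(M,\hat g)$. Let $x$ and $x'$ lie in one fiber of the resulting map, and choose $i$ with $x\in B(x_i,D)$. Then $u_i(x')\geq4D-\varepsilon c_n=3D$, so $x'\in B(x_i,7D)$. Hence $\width_{n-2}(M,g)\leq8D$. The bound on the filling radius follows from Lemma \ref{lem:nerve}. \qed

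\subsection{The spin case}
The following proof does not use Theorem \ref{thm:OA}. It follows the index argument of \cite{WXYZ}, with Theorem \ref{thm:deform} in place of the hypothesis on the asymptotic dimension.

\begin{proposition}
If $M$ in Theorem \ref{thm:spectral}(1) is spin, then $\fillrad_\Q(M)\leq14C_0(\mu)n/\sigma$.
\end{proposition}

\begin{proof}
Keep the notation of Section \ref{sec:width}, and let $\mathcal N$ be the nerve of the cover $\{B(x_i,7D)\}$. Fix a smooth $\chi\colon\R\to[0,1]$ that vanishes on $(-\infty,D]$ and equals $1$ on $[4D,\infty)$. By \eqref{eq:ui}, $\sum_l\chi(u_l)\geq1$, and the functions $\chi(u_i)/\sum_l\chi(u_l)$ define a proper map $\Phi\colon M\to\mathcal N$. Its proper homotopy class does not depend on $\varepsilon$. By Lemma \ref{lem:nerve}, it suffices to show that $\Phi_*[M]=0$ rationally.

Suppose not, and first let $n$ be even. Then $\langle\Phi^*\alpha,[M]\rangle\neq0$ for some $\alpha\in H_c^n(\mathcal N;\Q)$. A positive multiple of $\alpha$ is the Chern character of a class $[e]-[e_0]$, where $e$ is a projection-valued function on $\mathcal N$ equal to the constant $e_0$ outside a finite subcomplex. We may take $e$ to be a smooth function of finitely many barycentric coordinates. The bundle defined by $e\circ\Phi$ then has curvature at most $C\varepsilon^2$ in the metric $\hat g$, with $C$ independent of $\varepsilon$.

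Let $\mathsf D$ be the Dirac operator of $\hat g$ twisted by this bundle or by $e_0$. The Lichnerowicz formula, Kato's inequality and $S(\hat g,\hat f)\geq1$ give
\[
\int|\mathsf D\psi|^2\geq\int\Big(\big|\nabla|\psi|\big|^2+\big(\tfrac14\Sc_{\hat g}-C\varepsilon^2\big)|\psi|^2\Big)\geq\big(\tfrac14-C\varepsilon^2\big)\int|\psi|^2
\]
for compactly supported $\psi$. For small $\varepsilon$ both operators are therefore invertible. By the relative index theorem \cite{GL,Bunke}, the difference of their indices is a nonzero multiple of $\langle\Phi^*\alpha,[M]\rangle$. This is a contradiction.

If $n$ is odd, use the same argument on $(M\times\R,\hat g+d\tau^2)$, with the map $(\Phi,\varepsilon\tau)$ and the product of $\alpha$ with a generator of $H^1_c(\R)$.
\end{proof}

\appendix

\section{Sharpness of the estimates}

\begin{example}\label{ex:sphere}
The round $n$-sphere of radius $R$ has scalar curvature $\sigma^2=n(n-1)/R^2$. By Katz \cite{Katz}, its filling radius is
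\[
\frac R2\arccos\Big(-\frac1{n+1}\Big)>\frac\pi4\cdot\frac{n-1}{\sigma}.
\]
So both bounds in Theorem \ref{thm:main} are optimal up to a universal factor, in every dimension.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:spectral}(2)]
It suffices to treat $\gamma=4n/k$. On $\R\times\R^{n-1}$ let
\[
g=d\tau^2+e^{2V(\tau)}g_{\R^{n-1}},\qquad V=\sigma^2\tau^2/4,\qquad\psi=e^{-kV/2}.
\]
Then
\[
\Sc_g=-2k\ddot V-kn\dot V^2,\qquad-\frac{\Delta\psi}{\psi}=\frac k2\ddot V+\frac{k^2}4\dot V^2 .
\]
Hence $-\gamma\Delta\psi+\Sc_g\psi=2\ddot V\psi=\sigma^2\psi$, which implies \eqref{eq:spectral}.

The metric $g$ dominates the Euclidean metric, so it is complete. The identity map to Euclidean $\R^n$ is proper and $1$-Lipschitz. It extends, coordinate by coordinate, to a Lipschitz map on $L^\infty(M)$, under which preimages of bounded sets meet each $R$-neighborhood of $M$ in bounded sets. A locally finite filling of $M$ in such a neighborhood would therefore kill the fundamental class of $\R^n$, which is impossible.
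\end{proof}

The exact constant remains open. The natural candidate is given by the round sphere.

\begin{conjecture}
If $(M^n,g)$ is complete and $\Sc_g\geq n(n-1)$, then
\[
\fillrad(M)\leq\tfrac12\arccos\big(-\tfrac1{n+1}\big).
\]
\end{conjecture}

Wilhelm \cite{Wilhelm} proved this inequality for sectional curvature at least $1$. Theorem \ref{thm:main} proves it only up to a factor that does not depend on $n$.

\end{document}
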